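# Derived geometric Satake over the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a derived geometric Satake equivalence with coefficients in the sphere spectrum. For a connected reductive group $G$, the spherical Hecke category of Borel-equivariant sheaves of spectra has an Adams–Novikov degeneration. We identify its special fiber, monoidally, with perfect complexes on a stack over the moduli of formal groups. For simply-laced $G$, the fiber of this stack over a formal group $\mathbf G$ is $\mathrm{Hom}(\mathbf G^\vee,G)/\check G$. We invert $2$, and also $3$ in type $G_2$; for $\mathrm{GL}_n$ we invert nothing. The theorem also covers $\mathrm{MU}$, $\mathrm{ku}$ and $\mathrm{tmf}$, and has an Iwahori version.

## 1. Introduction

Our aim in this article is to carry the derived geometric Satake equivalence over to sheaves of spectra. Devalapurkar names Langlands duality over the sphere as the long-term purpose of his work on $\mathrm{ku}$ [D2, §1.4]. In [D2, §5.3] he lays out what a Satake equivalence over $\mathrm{MU}$ should say, but neither side of it is constructed there. We construct both sides for Borel-equivariant sheaves, identify them, and descend the identification to the sphere.

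### 1.1. Satake with generalized coefficients

Let $G$ be a connected reductive group over $\mathbf C$, with affine Grassmannian $\mathrm{Gr}$ and dual group $\check G$.

**Theorem 1.1.1** (Bezrukavnikov–Finkelberg [BF]). *There is a monoidal equivalence $\mathrm{Shv}^c_{G[\![t]\!]}(\mathrm{Gr};\mathbf C)\simeq \mathrm{Perf}(\check{\mathfrak g}^*[2]/\check G)$.*

The Iwahori version is due to Arkhipov, Bezrukavnikov and Ginzburg [ABG]. Over the sphere one cannot ask for an algebraic description of the left-hand side itself, since for trivial $G$ it is the category of finite spectra. What one has in that case is the Adams–Novikov spectral sequence. Its categorical form is a degeneration of spectra to sheaves on the moduli stack $\mathcal M_{\mathrm{fg}}$ of formal groups [Ps, GWX]. It was proposed in [D1] that Satake with generalized coefficients should take this shape, with the degeneration supplied by the even filtration [HRW].

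The closest earlier results are the following.

- For simply-laced $G$ and coefficients in $\mathrm{KU}$ or elliptic cohomology, [D1] describes the degeneration of the category of *local systems* on $\mathrm{Gr}$, after base change to an algebraically closed field. This sees the regular locus of the dual stack.
- For simply-laced $G$ and coefficients in $\mathrm{ku}[1/|W|]$, [D2] proves an equivalence for a substitute category built from $\mathrm{ku}^G_*(\Omega G)$ rather than from sheaves.
- Over the sphere, [D2, §5.4] has a nonequivariant calculation for $\Omega\mathrm{SU}(n)$.

For ordinary coefficients in good characteristic, see [AR, MR2]. For K-theoretic and complex-oriented Soergel theory, see [CK, EE, Liu].

### 1.2. The main theorem

**Setup 1.2.1.** Put $\mathbf Z'=\mathbf Z$ if $G=\mathrm{GL}_n$, put $\mathbf Z'=\mathbf Z[1/6]$ if $G$ has a factor of type $G_2$, and put $\mathbf Z'=\mathbf Z[1/2]$ otherwise. A connective $\mathbf E_\infty$-ring $k$ with $\pi_0k=\mathbf Z'$ is *admissible* if $\mathrm{MU}_*k$ is even and finite free over $\mathbf Z'$ in each degree. Examples are the corresponding localizations of the sphere, $\mathrm{MU}$, $\mathrm{ku}$ and $\mathrm{tmf}$.

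Sheaves on $\mathrm{Gr}$ are sheaves of $k$-modules in the analytic topology, equivariant in the Borel sense, with finite-dimensional support and perfect stalks. A sheaf is *even* if its stalks and costalks become finite sums of even shifts of $\mathbf Z'$ after applying $-\otimes_k\mathbf Z'$. Let $\mathrm{Sph}(k)$ be the thick subcategory generated by the even $G[\![t]\!]$-equivariant sheaves. It is closed under convolution, and it contains the extension by zero of the constant sheaf on every orbit (Lemmas 5.1.1 and 5.2.2).

On the dual side there is a split reductive group $G^\dagger$ over $\mathbf Z'$, with an action of $\check G$, whose Lie algebra is $\check{\mathfrak g}^*$. If $G$ is simply-laced, then $G^\dagger$ is the Chevalley form of $G$. Following [D2], we attach to a formal group $\mathbf G$ with Cartier dual $\mathbf G^\vee$ the stack $\mathrm{Hom}(\mathbf G^\vee,G^\dagger)/\check G$.

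Let $\mathcal Y_{G,k}$ be the family of these stacks over the stack presented by $\pi_{2*}(k\otimes \mathrm{MU}^{\otimes\bullet+1})$. For the sphere, the base is $\mathcal M_{\mathrm{fg}}$ over $\mathbf Z'$. Graded rings are completed here in the same way as $\mathrm{MU}^*(BT)$; the precise definitions are 2.1.4 and 5.2.1. Using Borel subgroups gives $\mathcal Y_{B,k}$.

**Theorem 1.2.2.** *Let $k$ be admissible, and let $\mathrm{Sph}^{\mathrm{gr}}(k)$ be the topologically defined category of Construction 5.2.1.*

(a) *There is a monoidal functor $F\mapsto F^{\mathrm{gr}}$ from even sheaves to $\mathrm{Sph}^{\mathrm{gr}}(k)$. For even $F$ and $F'$, the spectrum $\mathrm{Map}(F,F')$ has a natural complete and exhaustive filtration with graded pieces $\Sigma^{2j}\mathrm{Map}(F^{\mathrm{gr}}\langle j\rangle,F'^{\mathrm{gr}})$.*

(b) *There is a monoidal equivalence, natural in $k$,*
$$\mathrm{Sph}^{\mathrm{gr}}(k)\simeq \mathrm{Perf}(\mathcal Y_{G,k}).$$

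(c) *The same statements, without monoidal structures, hold for Iwahori-equivariant sheaves and $\mathcal Y_{B,k}$.*

**Corollary 1.2.3.** *Even sheaves $F,F'$ determine perfect complexes $V_F,V_{F'}$ on $\mathcal Y_{G,k}$ and a conditionally convergent spectral sequence*
$$\mathrm{Ext}^s(V_F\langle j\rangle,V_{F'})\Rightarrow\pi_{2j-s}\mathrm{Map}(F,F').$$
*In particular, the coherent cohomology of $\mathcal Y_{G,k}$ abuts to $\pi_*k^{BG}$.*

For the sphere, the last spectral sequence abuts to the stable cohomotopy of $BG$, and for trivial $G$ it is that of Adams–Novikov.

**Example 1.2.4.** For $k=\mathrm{ku}$ and simply-laced $G$, the dual stack is the $\beta$-adic completion of the stack $G_\beta/\check G$ of [D2] (see Remark 5.2.3). We thus get a completed form of the $\mathrm{ku}$-theoretic Satake theorem of *loc. cit.* for actual sheaves, with $2$ inverted in place of $|W|$.

**Remark 1.2.5.** The theorem includes the odd primes dividing $|W|$, among them the torsion primes $3$ and $5$ of $E_8$. It does not treat genuine equivariance, or the prime $2$ for general $G$. Appendix A exhibits an obstacle in each case.

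### 1.3. The proof of Theorem 1.2.2

**Strategy 1.3.1.**

(a) Descent along $k\to k\otimes\mathrm{MU}$ and Postnikov truncation reduce us to truncated even rings. Over these the equivalence must be canonical: it cannot depend on a complex orientation.

(b) Morphisms between Bott–Samelson objects, on either side, are determined by two localizations. Rationally, the formal group is additive. After inverting Euler classes, everything reduces to the torus. We embed both sides into one category built from these two localizations.

(c) The logarithm gives a canonical rational Kostant section, but its $W$-equivariant structure has denominators. We clear them with the correction $\prod_{\alpha>0}\alpha\big(\sqrt{\log(e_\alpha)/e_\alpha}\big)$, which is canonical modulo integral elements. This is the main new point, and the main reason for inverting $2$.

(d) Descent along $BT\to BG$ passes from the Iwahori category to the spherical one.

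Comparing the two sides through Soergel-type modules is the method of Dodd [Do] and Mautner–Riche [MR1, MR2]. Our target category is modeled on Abe's [Ab], and the full faithfulness argument descends from Ginzburg's [Gi]. The correction in (c) resembles a change of $a$-data in [LS].

### 1.4. Notation

Fix a maximal torus $T\subset G$, with Weyl group $W$, roots $\Phi$, and $\Lambda=X_*(T)=X^*(\check T)$. Borel subgroups on the dual side have negative roots. The *positive cone* in $\Lambda$ is the monoid spanned by the positive coroots of $G$.

Put $W_{\mathrm{ext}}=W\ltimes\Lambda$, with the Coxeter structure of [MR1, §2.2], simple reflections $S_{\mathrm{aff}}$, and length zero subgroup $\Omega$. Let $I\subset G[\![t]\!]$ be the Iwahori subgroup containing $T$ that induces this Coxeter structure.

A class in $\pi_{2j}$ has weight $j$. The shift $\langle1\rangle$ raises weights by one; on sheaves on $\mathrm{Gr}$ it is $\Sigma^2$. We write $\mathrm{Hom}^\bullet(E,E')=\bigoplus_j\mathrm{Hom}(E\langle j\rangle,E')$, and $h\mathcal A$ for the homotopy category of $\mathcal A$. Functors and fiber products are derived. For the six operations on sheaves of spectra, see [Vo].

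## 2. The dual stack

### 2.1. Formal groups and the dual group

**Setup 2.1.1.** A *test ring* is an $\mathbf E_\infty$-ring $k$ with $\pi_0k=\mathbf Z'$ whose homotopy lies in nonnegative even degrees and is, in total, a finite free $\mathbf Z'$-module. Until §5.2, $k$ is a test ring.

Put $A=\pi_{2*}k$. Its ideal $A_+$ of positive weights is nilpotent. Since $A$ is bounded,
$$\mathbf G=\mathrm{Spec}\,\pi_{2*}k^{\mathbf{CP}^\infty}=\mathrm{Spec}\,A[x]$$
is a graded group scheme. The coordinate $x$ has weight $-1$, and is always chosen to reduce to the standard generator modulo $A_+$. Thus $\mathbf G$ is a nilpotent deformation of $\mathbf G_a$, and the logarithm is a canonical isomorphism $\mathbf G_{\mathbf Q}\cong\mathbf G_a$.

Put $R=\pi_{2*}k^{BT}=\mathcal O(\Lambda\otimes\mathbf G)$, and let $e_\chi\in R$ be the Euler class of a character $\chi$. By graded Nakayama, finite projective graded $R$-modules are free.

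**Lemma 2.1.2.** *If $H$ is a smooth affine group over $\mathbf Z'$, then $H_{\mathbf G}=\mathrm{Hom}(\mathbf G^\vee,H_A)$ is a smooth affine graded $A$-scheme whose reduction modulo $A_+$ is $\mathrm{Lie}(H)$. The logarithm identifies $H_{\mathbf G}\otimes\mathbf Q$ with $\mathrm{Lie}(H)\otimes A_{\mathbf Q}$.*

*Proof.* An $S$-point is a Hopf pairing between $\mathcal O(H)_S$ and $S[x]$. It is determined by the functional $\langle-,x\rangle$, subject to closed conditions, so $H_{\mathbf G}$ is an affine scheme. For the additive group, the conditions say that this functional is a derivation. This gives the two identifications. It also shows that $H_{\mathbf G}$ is of finite type, since $A_+$ is nilpotent.

Let $J\subset S$ have square zero. Since $H$ is smooth, a homomorphism over $S/J$ lifts to a map of formal schemes over $S$. Its failure to be multiplicative is a $2$-cocycle in the bar complex computing $\mathrm{Ext}^2_{(S/J)[x]}(S/J,\mathrm{Lie}(H)\otimes J)$. This group vanishes, so the lift can be corrected to a homomorphism. ∎

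**Construction 2.1.3.** For $\alpha\in\Phi$, let $m_\alpha$ be its squared length divided by that of a shortest root in its irreducible component. This is a unit of $\mathbf Z'$. Let $G^\dagger$ be the split group over $\mathbf Z'$ with cocharacter lattice
$$L=\{\lambda\in\Lambda:\ m_\alpha\mid\langle\alpha,\lambda\rangle\text{ for all }\alpha\},$$
roots $\alpha/m_\alpha$, and coroots $m_\alpha\check\alpha$.

We have $\langle\alpha/m_\alpha,m_\beta\check\beta\rangle=\langle\beta,\check\alpha\rangle$. So pinnings identify the adjoint groups of $G^\dagger$ and $\check G$, and $\check G$ acts on $G^\dagger$. The natural pairing of $L$ with $X^*(T)$ extends to an invariant pairing of $\mathfrak g^\dagger$ with $\check{\mathfrak g}$, whose value on opposite root vectors is $m_\alpha$. It is perfect over $\mathbf Z'$. Hence $\mathfrak g^\dagger\cong\check{\mathfrak g}^*$, and $\mathfrak p^\dagger\cong(\check{\mathfrak g}/\check{\mathfrak n}_P)^*$ for each standard parabolic. Also $T^\dagger_{\mathbf G}=L\otimes\mathbf G=\mathrm{Spec}\,R$.

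**Definition 2.1.4.** For a standard parabolic, put
$$\mathcal Y_P=P^\dagger_{\mathbf G}/(\check P\rtimes\mathbf G_m),\qquad \mathcal Y=\mathcal Y_B .$$
The group $\mathbf G_m$ acts by the weight grading composed with conjugation by the cocharacter $\pm\rho$ of the adjoint group. The sign is chosen so that the simple root vectors of $\mathfrak b^\dagger$ are fixed. This is the shearing used in [D2].

The map $\pi_P:\mathcal Y\to\mathcal Y_P$ is a closed immersion into a $\check P/\check B$-bundle, followed by the projection. Both stacks are smooth over $A$, so $\pi_P$ is proper of finite Tor-amplitude.

Put $e=\prod_{\alpha\in\Phi}e_{\alpha/m_\alpha}$ and $U=\mathrm{Spec}\,R[1/e]$. The element $e$ is $W$-invariant, and is a unit times $\prod e_\alpha$. It extends to $\mathcal Y_G$, as a coefficient of the characteristic polynomial of $x$ acting on $\mathfrak g^\dagger$. No root vanishes modulo a prime of $\mathbf Z'$, so $e$ is a nonzerodivisor on every $R/p$. Therefore
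$$R[1/e]/R\ \text{ is torsion-free},\qquad R=R[1/e]\cap R_{\mathbf Q}.\tag{2.1}$$
Moreover
$$\mathcal Y_P[1/e]=U/(N_{\check P}(\check T)\rtimes\mathbf G_m).\tag{2.2}$$
Indeed, $\check P\times^{N_{\check P}(\check T)}U\to P^\dagger_{\mathbf G}[1/e]$ is a map of smooth $A$-schemes. Modulo $A_+$ it is the usual description of the regular semisimple locus, so it is an isomorphism.

### 2.2. Line bundles

Let $\mathcal O(\lambda)$ be the line bundle on $\mathcal Y$ given by the character $\lambda$ of $\check B$.

**Lemma 2.2.1.**

(a) *$\mathrm{RHom}^\bullet(\mathcal O,\mathcal O)=R$, and $\mathrm{RHom}^\bullet(\mathcal O,\mathcal O(\lambda))=0$ unless $-\lambda$ lies in the positive cone.*

(b) *The objects $\mathcal O(\lambda)\langle j\rangle$ generate $\mathrm{Perf}(\mathcal Y)$ as a thick subcategory, and every line bundle is one of them.*

(c) *$\pi_P^!\cong\pi_P^*\langle d\rangle$, where $d=\dim\check P/\check B$.*

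*Proof.* By flatness and reduction modulo $A_+$, the $\check T$-weights of $\mathcal O(B^\dagger_{\mathbf G})$ lie in the positive cone, and its $\check T$-invariants are $R$. Let $\check N$ be the unipotent radical of $\check B$. The augmentation ideal of $\mathcal O(\check N)$ has nonzero weights in the positive cone. Cohomology on $\mathcal Y$ is computed by the $\check T$-invariants in the normalized cobar complex of $\check N$. This proves (a).

Let $E$ be perfect, and let $i^*E$ be its restriction to $\mathrm{Spec}\,R$. Choose $\lambda$ minimal among the finitely many $\check T$-weights of $i^*E$. By graded Nakayama, all weights of $E$ lie above weights of $i^*E$, and $E$ agrees with $i^*E$ in weight $\lambda$. The cobar complex then gives $\mathrm{RHom}^\bullet(\mathcal O(\lambda),E)=(i^*E)_\lambda$.

The cofiber of $\mathcal O(\lambda)\otimes_R(i^*E)_\lambda\to E$ has fewer weights on $\mathrm{Spec}\,R$, and an object with none is zero. Induction proves the first part of (b). For a line bundle, one step suffices.

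The relative dualizing complex of $\pi_P$ is a line bundle. Its fiber at the origin is $\det(\mathfrak p^\dagger/\mathfrak b^\dagger)\otimes\det(\check{\mathfrak p}/\check{\mathfrak b})^{-1}$. The $\check T$-weights and the shearing cancel, leaving weight $d$. Now (c) follows from (b). ∎

### 2.3. An integral Kostant section

All maps in this subsection are $\mathbf G_m$-equivariant, and we leave the quotient by $\mathbf G_m$ out of the notation.

**Recollection 2.3.1** (Kostant [Ko]). Over $A_{\mathbf Q}$ we have $\mathrm{Spec}\,R_{\mathbf Q}=\mathfrak t$ and $\mathcal Y_P=\mathfrak p^\dagger/\check P$. Let $f\in\mathfrak b^\dagger$ be the sum of the simple root vectors, and put $\kappa(t)=t+f$.

There is a unique element $v_{w,t}$ of the unipotent group opposite to $\check N$ that conjugates $t+f$ to $wt+f$. These elements descend $\kappa:\mathfrak t\to\mathcal Y$ to maps $\kappa_P:\mathfrak t/\!\!/W_P\to\mathcal Y_P$. The base change of $\pi_P$ along $\kappa_P$ is $\mathfrak t\to\mathfrak t/\!\!/W_P$.

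Over $U_{\mathbf Q}$, write $t+f=\mathrm{Ad}(u_t)t$ with $u_t\in\check N$. Then
$$n_0(w)_t=u_{wt}^{-1}v_{w,t}u_t$$
is a cocycle with values in $N(\check T)$, lifting $W$.

Let $s=s_\alpha$ be simple, and view $\alpha$ as a coroot of $\check G$, with associated homomorphism $\varphi:\mathrm{SL}_2\to\check G$. An $\mathfrak{sl}_2$-calculation gives
$$v_{s,t}=\varphi\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad c=-\log(e_\alpha)/m_\alpha .$$
The element $n_0(s)_t$ lies in the Levi factor of $\check P_s$, so it may be computed in the Levi quotient. There it is the image of a matrix with upper right entry $c$ which normalizes the torus and lifts $s$. Hence
$$n_0(s)=\alpha(c)\,\tilde s,\qquad \tilde s=\varphi\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\tag{2.3}$$
This is not defined over $U$ in general, because the logarithm has denominators.

Let $\mathfrak m$ be the weight zero part of $A_+R$, which is a nilpotent ideal. Put
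$$D=(1+\mathfrak m_{\mathbf Q})/(1+\mathfrak m),$$
written additively. Let $d_\alpha\in D$ be the class of $\log(e_\alpha)/e_\alpha$. It is independent of the coordinate $x$, hence natural in $k$. It satisfies $wd_\alpha=d_{w\alpha}$, and $d_{-\alpha}=d_\alpha$ because the logarithm is odd.

If $2$ is invertible, then $1+\mathfrak m$ and $1+\mathfrak m_{\mathbf Q}$ are uniquely $2$-divisible, and so is $D$. Define $h\in X^*(T)\otimes D$ by
$$h=\tfrac12\sum_{\alpha>0}\alpha\otimes d_\alpha,\qquad\text{or}\qquad h=\sum_{i<j}\epsilon_i\otimes d_{\epsilon_i-\epsilon_j}\ \text{ if }G=\mathrm{GL}_n .$$
A simple reflection $s_\alpha$ permutes the positive roots other than $\alpha$. So in both cases
$$h-s_\alpha h=\alpha\otimes d_\alpha .\tag{2.4}$$
Lift $h$ to an element of $\check T(R_{\mathbf Q})$ of weight zero. The lift is well defined up to $\check T(R)$.

**Proposition 2.3.2.** *The cocycle $n(w)_t=h(wt)^{-1}n_0(w)_t\,h(t)$ takes values in $N(\check T)(R[1/e])$.*

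*Proof.* It suffices to treat a simple reflection $s=s_\alpha$. By (2.3), as a function of $st$,
$$n(s)\tilde s^{-1}=h^{-1}\cdot\alpha\big(\log(e_\alpha)/m_\alpha\big)\cdot s(h).$$
The element $e_\alpha/m_\alpha$ is a unit on $U$. The remaining factor has class $-h+\alpha\otimes d_\alpha+sh$, which is zero by (2.4). ∎

By (2.2), the cocycle $n$ defines maps $\kappa^U_P:U/W_P\to\mathcal Y_P$. The base change of $\pi_P$ along $\kappa^U_P$ is $U\to U/W_P$. Over $U_{\mathbf Q}$, conjugation by $u_th(t)$ identifies $\kappa^U_P$ with $\kappa_P$, compatibly for all $P$.

## 3. A full faithfulness criterion

### 3.1. Lattices

**Definition 3.1.1.** An object $M$ of $\mathcal K$ consists of a finite free graded $R_{\mathbf Q}$-module $M_{\mathbf Q}$ and finite projective graded $R[1/e]$-submodules $M_\lambda\subset M_{\mathbf Q}[1/e]$ for $\lambda\in\Lambda$, such that
$$M_{\mathbf Q}[1/e]=\bigoplus_\lambda M_\lambda\otimes\mathbf Q .$$
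Morphisms are maps of $M_{\mathbf Q}$ which preserve each $M_\lambda$. A sequence is *exact* if it is exact on $M_{\mathbf Q}$ and on each $M_\lambda$.

The category $\mathcal K$ is symmetric monoidal, idempotent complete, and functorial in $k$. Let $R_\lambda$ be the object with $M_{\mathbf Q}=R_{\mathbf Q}$ and $M_\lambda=R[1/e]$. By (2.1), $\mathrm{End}^\bullet(R_0)=R$.

The group $W_{\mathrm{ext}}$ acts on $R$ through $W$. It acts on $\mathcal K$ by twisting the $R$-structure and setting $(wM)_{w\lambda}=M_\lambda$. For a finite reflection subgroup $W_J\subset W_{\mathrm{ext}}$, define $\Theta_JM$ by
$$(\Theta_JM)_{\mathbf Q}=R_{\mathbf Q}\otimes_{R_{\mathbf Q}^{W_J}}M_{\mathbf Q}.$$
After inverting $e$, this module is $\bigoplus_{w\in W_J}(wM)_{\mathbf Q}[1/e]$, and we give it the lattices $\bigoplus_w(wM)_\lambda$. For a single reflection we write $\Theta_s$. Clearly $w\Theta_sw^{-1}\cong\Theta_{wsw^{-1}}$.

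**Lemma 3.1.2.** *There is an exact sequence $0\to sM\langle-1\rangle\to\Theta_sM\to M\to0$, and $\Theta_s\langle1\rangle$ is right adjoint to $\Theta_s$.*

*Proof.* Let $s_\alpha$ be the linear part of $s$. Choose a generator $a$ of the ideal $(e_\alpha)$ with $s(a)=-a$. If $2$ is invertible, take $a=e_\alpha-e_{-\alpha}$. For $\mathrm{GL}_n$, take $a=e_{\epsilon_i}-e_{\epsilon_j}$. Then $R_{\mathbf Q}=R^s_{\mathbf Q}\oplus aR^s_{\mathbf Q}$, and $a$ is a unit on $U$.

The map $m\mapsto\frac12(1\otimes am-a\otimes m)$ has components $(0,am)$. This gives the exact sequence.

A morphism $\Theta_sM\to M'$ is an $R^s_{\mathbf Q}$-linear map $g:M_{\mathbf Q}\to M'_{\mathbf Q}$ whose linear and semilinear parts $g_1,g_2$ respect the lattices. Such $R^s_{\mathbf Q}$-linear maps correspond bijectively to the $R_{\mathbf Q}$-linear maps
$$m\mapsto\tfrac12\big(a\otimes g(m)+1\otimes g(am)\big).$$
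The components of this map are $(ag_1,-ag_2)$, so the two lattice conditions agree. ∎

Let $\mathcal{BS}\subset\mathcal K$ be the smallest full subcategory which contains $R_0$ and is closed under shifts, sums, retracts, the functors $\Theta_s$ for $s\in S_{\mathrm{aff}}$, and $\Omega$.

### 3.2. The criterion

Let $\mathcal C$ be either the category of $I$-equivariant sheaves on $\mathrm{Gr}$ or $\mathrm{Perf}(\mathcal Y)$. Call a mapping spectrum *pure* if it is even in the first case, and discrete in the second.

**Setup 3.2.1.** Suppose that $\mathcal C$ is equipped with:

- exact functors $\Theta_s$ for $s\in S_{\mathrm{aff}}$, and autoequivalences $\omega$ for $\omega\in\Omega$;
- a collection of objects $\nabla$, including an object $\delta$, whose shifts generate a subcategory $\mathcal F$ under extensions;
- an $R$-linear graded functor $\mathbb H:\mathcal F\to\mathcal K$ taking cofiber sequences to exact sequences.

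Assume the following.

(i) $\mathbb H\delta=R_0$, the graded endomorphism spectra of $\delta$ are pure, and $\mathrm{End}^\bullet(\delta)=R$. Each $\nabla$ is either a shift of $\delta$, or satisfies $\mathrm{Map}(\delta\langle j\rangle,\nabla)=0$ for all $j$ and has $\mathbb H\nabla$ isomorphic to a shift of $R_\lambda$ with $\lambda\ne0$.

(ii) The functors $\Theta_s$ and $\omega^{\pm1}$ preserve $\mathcal F$ and commute with multiplication by $e$. The functor $\Theta_s\langle1\rangle$ is right adjoint to $\Theta_s$.

(iii) For $E\in\mathcal F$, we have $\mathbb H\Theta_sE\cong\Theta_s\mathbb HE$ and $\mathbb H\omega^{\pm1}E\cong\omega^{\pm1}\mathbb HE$.

(iv) For $E,E'\in\mathcal F$, the functor $\mathbb H$ identifies $\mathrm{Hom}^\bullet(E,E')[1/e]$ with $\bigoplus_\lambda\mathrm{Hom}^\bullet((\mathbb HE)_\lambda,(\mathbb HE')_\lambda)$.

Let $\mathcal P\subset\mathcal C$ be the closure of $\delta$ under shifts, sums, retracts, $\Theta_s$ and $\omega^{\pm1}$.

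**Proposition 3.2.2.** *Mapping spectra in $\mathcal P$ are pure, and $\mathbb H$ induces an equivalence $h\mathcal P\simeq\mathcal{BS}$.*

*Proof.* Let $E'\in\mathcal F$. By (i), the spectra $\mathrm{Map}(\delta\langle j\rangle,E')$ are pure. Moreover $\mathrm{Hom}^\bullet(\delta,-)$ is exact on $\mathcal F$, with finite free values. The functor $\mathrm{Hom}^\bullet(R_0,\mathbb H-)$ is left exact, and the two functors agree on each $\nabla$. By the five lemma they agree on $\mathcal F$.

Now let $E=\Psi\delta$, where $\Psi$ is a composite of functors $\Theta_s$ and $\omega^{\pm1}$. Let $\Psi'$ be its right adjoint, and put
$$X=\mathrm{Hom}^\bullet(E,E'),\qquad X'=\mathrm{Hom}^\bullet(\mathbb HE,\mathbb HE').$$
By (ii), $\mathrm{Map}(E,E')$ is pure, and $X\cong\mathrm{Hom}^\bullet(\delta,\Psi'E')$ compatibly with multiplication by $e$. The right-hand side is $R$-free. Hence $X\subset X[1/e]$, and the quotient is torsion-free by (2.1). By (iv), we have inclusions $X\subset X'\subset X[1/e]$.

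On the other hand, (iii) and Lemma 3.1.2 give
$$X'\cong\mathrm{Hom}^\bullet(R_0,\mathbb H\Psi'E')\cong\mathrm{Hom}^\bullet(\delta,\Psi'E').$$
So $X$ and $X'$ have the same finite rank over $\mathbf Z'$ in each weight. The quotient $X'/X$ is therefore both torsion and torsion-free, and vanishes.

This proves full faithfulness, which passes to retracts. The essential image is $\mathcal{BS}$ by (iii). ∎

## 4. The Iwahori equivalence

### 4.1. The topological side

Let $j_\lambda$ be the inclusion of the $I$-orbit of $t^\lambda$. Put $\Delta_\lambda=j_{\lambda!}k$, $\nabla_\lambda=j_{\lambda*}k$ and $\delta=\nabla_0$. Call a sheaf *$*$-even* or *$!$-even* if its stalks or its costalks, respectively, satisfy the condition of Setup 1.2.1.

Over a test ring, such a stalk or costalk is a sum of even shifts of $k$. An $I$-equivariant local system on an orbit with such a fiber is a sum of shifts of the constant one, because $k$ is even and $BT$ has even cells.

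Hence the $!$-even sheaves form the extension closure $\mathcal F$ of the $\nabla_\lambda\langle j\rangle$. Similarly, the $*$-even sheaves form the extension closure of the $\Delta_\lambda\langle j\rangle$. It follows that the mapping spectrum from a $*$-even sheaf to a $!$-even sheaf is even.

For $E\in\mathcal F$, the $R$-module $\pi_{2*}\Gamma_T(\mathrm{Gr},E)$ is finite free. Every orbit is an affine space whose $T$-weights are roots. So the localization theorem splits this module, after inverting $e$, into summands indexed by the fixed points $t^\lambda$. This defines $\mathbb HE\in\mathcal K$, naturally in $k$, with $\mathbb H\nabla_\lambda=R_\lambda$.

**Lemma 4.1.1.** *Let $P\supset I$ be a parahoric subgroup with Weyl group $W_J$, and let $\pi:I\backslash\mathrm{Gr}\to P\backslash\mathrm{Gr}$ be the projection. Then $\pi^*\pi_*$ preserves $!$-even sheaves and $*$-even sheaves. For $E\in\mathcal F$ we have $\mathbb H\pi^*\pi_*E\cong\Theta_J\mathbb HE$.*

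*Proof.* The sheaf $\pi_*\nabla_\lambda$ is the $*$-extension of a local system on a $P$-orbit. The fiber of this local system is the cohomology of an affine bundle over a partial flag variety, so it is even. The $P$-orbit is smooth, so the costalks are even. Since $\pi$ is proper, the same argument with compact supports applies to $\Delta_\lambda$.

Rationally, the $T$-equivariant cohomology of $\pi^*\pi_*E$ is obtained from the $P$-equivariant cohomology of $\pi_*E$ by extending scalars from $R_{\mathbf Q}^{W_J}$. After inverting $e$, the integral cohomology is a sum over the fixed points $w\in W_J$ of $P/I$, and the summand at $w$ is the cohomology of the translate of $E$ by $w$. This is the definition of $\Theta_J$. ∎

Let $\Theta_s=\pi_s^*\pi_{s*}$ for the minimal parahoric $P_s$, and let $\Omega$ act through the normalizer of $I$.

**Proposition 4.1.2.** *These data satisfy Setup 3.2.1, and $\mathcal P$ is the category of even sheaves.*

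*Proof.* Condition (i) is clear, and (iv) is the localization theorem. The Thom isomorphism gives $\pi_s^!\cong\pi_s^*\langle1\rangle$, hence the adjunction in (ii). We have $\pi_{2*}k^{BP_s}=R^s$, by averaging if $2$ is invertible and by the classical calculation for $\mathrm{GL}_n$. This ring contains $e$, so $\Theta_s$ commutes with $e$. The rest of (ii) and (iii) follows from Lemma 4.1.1, which also shows that objects of $\mathcal P$ are even.

Conversely, let $F$ be even. For each $\mu$, a Bott–Samelson resolution gives $Q_\mu\in\mathcal P$ and a map $\Delta_\mu\to Q_\mu$ with $*$-even cofiber. Thus $\mathrm{Hom}^\bullet(Q_\mu,F)\to\mathrm{Hom}^\bullet(\Delta_\mu,F)$ is surjective.

We may therefore choose $Q\to F$, with $Q\in\mathcal P$, which is surjective on $\mathrm{Hom}^\bullet(\Delta_\mu,-)$ for every $\mu$. These modules are free, so the map splits on all costalks, and its fiber $K$ is $!$-even. Since $F$ is $*$-even, the boundary map $F\to\Sigma K$ vanishes. So $F$ is a retract of $Q$. ∎

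### 4.2. The coherent side

Let $\mathcal V\subset\mathrm{Perf}(\mathcal Y)$ consist of the objects $E$ for which $\kappa^*E$ and $E|_U$ are vector bundles. For such $E$, put $(\mathbb HE)_{\mathbf Q}=\kappa^*E$. Let $(\mathbb HE)_\lambda$ be the image of the $\check T$-weight $\lambda$ part of $E|_U$ under $u_th(t)$.

This submodule does not depend on the lift of $h$. Hence $\mathbb H:\mathcal V\to\mathcal K$ is a monoidal functor which is *natural in $k$*. The base change statements of §2.3 give
$$\mathbb H\pi_P^*\pi_{P*}E\cong\Theta_{W_P}\mathbb HE,\qquad \mathbb H\mathcal O(\lambda)\cong R_\lambda.\tag{4.1}$$
The second isomorphism is multiplication by the unit $\lambda(h)$ of $R_{\mathbf Q}$.

We use the following result about the additive group over a field.

**Theorem 4.2.1** ([BR, Theorem 1.6.1], [R1, Corollary 5.3.2]; see [MR1, §4.1]). *Let $H$ be a reductive group with simply-connected derived group over an algebraically closed field. Assume that the characteristic is not $2$ if $H$ has a factor $F_4$, and not $3$ if it has a factor $G_2$. Let $\pi_s$ be the map*
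$$\tilde{\mathfrak h}=H\times^B(\mathfrak h/\mathfrak n)^*\to H\times^{P_s}(\mathfrak h/\mathfrak n_{P_s})^* .$$
*Then the extended affine braid group acts weakly on $D^b\mathrm{Coh}^{H\times\mathbf G_m}(\tilde{\mathfrak h})$. Up to grading shifts, $T_s^{-1}$ acts by the fiber of $\pi_s^*\pi_{s*}\to\mathrm{id}$, and $\theta_\lambda$ acts by tensoring with $\mathcal O(\lambda)$.*

The Bernstein relations among the $T_s$ and $\theta_\lambda$ are invariant under reversing words, so we may regard this as a left action. We have $T_vT_w=T_{vw}$ when lengths add, and $\theta_\lambda=T_{t_\lambda}$ for dominant $\lambda$. The generator $T_s$ of any affine simple reflection is conjugate to that of a finite one [R2, Lemma 6.1.2].

To apply the theorem, choose a central isogeny $\check G^\sharp\to\check G$ whose source has simply-connected derived group. For $\mathrm{GL}_n$ take the identity. Let $\mathcal Y^\sharp$ be defined like $\mathcal Y$, with $\check B^\sharp$ acting on the same scheme $B^\dagger_{\mathbf G}$.

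Everything above applies to $\mathcal Y^\sharp$ with the larger lattice $\Lambda^\sharp$. In particular $h$ lifts, since outside the case of $\mathrm{GL}_n$ it is a combination of roots. The category $\mathrm{Perf}(\mathcal Y)$ is a direct factor of $\mathrm{Perf}(\mathcal Y^\sharp)$.

For a finite simple reflection $s$, put $\Theta_s=\pi_s^*\pi_{s*}$ on $\mathrm{Perf}(\mathcal Y^\sharp)$. By Lemma 2.2.1(c), its right adjoint is $\Theta_s\langle1\rangle$. Define $T_s^{-1}$ and its right adjoint $T_s$ by the cofiber sequences
$$T_s^{-1}\to\Theta_s\to\mathrm{id},\qquad \mathrm{id}\to\Theta_s\langle1\rangle\to T_s.\tag{4.2}$$
A *word* $b$ is a composite of the functors $T_s^{\pm1}$ and $\theta_\lambda=\mathcal O(\lambda)\otimes-$. Write $\bar b$ for its image in $W\ltimes\Lambda^\sharp$. A word preserves $\mathrm{Perf}(\mathcal Y)$ if $\bar b\in W_{\mathrm{ext}}$.

**Lemma 4.2.2.**

(a) *The functors $T_s$ and $T_s^{-1}$ are mutually inverse.*

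(b) *If $b$ and $b'$ represent the same element of the braid group, then $b\mathcal O$ is a shift of $b'\mathcal O$.*

(c) *Words preserve $\mathcal V$, and $\mathbb H(bE)\cong\bar b\,\mathbb HE\langle j_b\rangle$ for an integer $j_b$ which is additive in $b$.*

(d) *For finite $s$, the object $T_s^{\pm1}\mathcal O$ is a shift of $\mathcal O$.*

*Proof.* All of these functors commute with base change from $A$ to an algebraically closed field. Over such a field, the map $\mathfrak p^\dagger\to(\check{\mathfrak g}^\sharp/\check{\mathfrak n}_P)^*$ induces an isomorphism on the quotients by the corresponding Borel subspaces. So our $\pi_s$ is a base change of the map in Theorem 4.2.1 for $H=\check G^\sharp$, and our functors commute with pullback from $\tilde{\mathfrak h}/H$.

The unit and counit in (a) are therefore isomorphisms on line bundles over every geometric fiber. By Nakayama and Lemma 2.2.1(b), they are isomorphisms.

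In (b), the object $b'^{-1}b\mathcal O$ is trivial on each geometric fiber, up to grading. So it is a line bundle of $\check T$-weight zero, and Lemma 2.2.1(b) applies.

By base change, the pullbacks of $T_s^{-1}E$ along $\kappa$ and to $U$ are shifted $s$-twists of those of $E$. Thus $E$ lies in $\mathcal V$ if and only if $T_s^{-1}E$ does. Now (c) follows from (4.1) and Lemma 3.1.2.

Finally, $\mathcal Y^\sharp$ is a divisor of relative degree $2$ in a $\mathbf P^1$-bundle over $\mathcal Y_s^\sharp$. Hence $\pi_{s*}\mathcal O$ is a vector bundle of rank two, and $T_s^{-1}\mathcal O$ is a line bundle. Its $\check T$-weight is zero by (c). This proves (d). ∎

For an affine simple reflection $s$, choose a word $b$ and a finite $s'$ with $T_s=bT_{s'}b^{-1}$ in the braid group. Put $\Theta_s=b\Theta_{s'}b^{-1}$, and define $T_s$ likewise. Then (4.2) holds for all $s\in S_{\mathrm{aff}}$.

For $w\in W_{\mathrm{ext}}$, choose a word representing $T_w$, and put $\nabla_w=T_w\mathcal O$ and $\delta=\mathcal O$. For $\omega\in\Omega$, let $\omega$ be the word $T_\omega$, shifted so that $j_b=0$.

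**Proposition 4.2.3.** *These data satisfy Setup 3.2.1 on $\mathrm{Perf}(\mathcal Y)$, and $\mathcal P$ generates $\mathrm{Perf}(\mathcal Y)$.*

*Proof.* By Lemma 4.2.2(c), $\mathbb H\nabla_w$ is a shift of $R_{w(0)}$, and (iii) holds.

If $w\in W$, then $\nabla_w$ is a shift of $\mathcal O$. Otherwise $w\in Wt_\lambda W$ with $\lambda$ dominant and nonzero. Then $T_w=b_1\theta_\lambda b_2$ with $b_1,b_2$ in the finite braid group. By parts (b) and (d) of Lemma 4.2.2, $\mathrm{RHom}^\bullet(\mathcal O,\nabla_w)$ is a shift of $\mathrm{RHom}^\bullet(\mathcal O,\mathcal O(\lambda))$. This vanishes by Lemma 2.2.1(a), which proves (i).

In the braid group, $T_{sw}$ equals $T_sT_w$ or $T_s^{-1}T_w$. The corresponding sequence in (4.2), together with Lemma 4.2.2(b), exhibits $\Theta_s\nabla_w$ as an extension of shifts of $\nabla_w$ and $\nabla_{sw}$. Likewise $\omega^{\pm1}\nabla_w$ is a shift of $\nabla_{\omega^{\pm1}w}$. All these functors commute with $e$, since $e$ comes from $\mathcal Y_G$. This proves (ii). Condition (iv) follows from (2.2).

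The thick subcategory generated by $\mathcal P$ is stable under $\omega^{\pm1}$. By (4.2), it is stable under $T_s^{\pm1}$ for $s\in S_{\mathrm{aff}}$. Each $\theta_\lambda$ with $\lambda\in\Lambda$ is a product of such elements in the braid group. So this subcategory contains $\mathcal O(\lambda)$ by Lemma 4.2.2(b), and it is everything by Lemma 2.2.1(b). ∎

**Theorem 4.2.4.** *Let $\mathcal P^{\mathrm{top}}$ be the category of even $I$-equivariant sheaves. There is an equivalence $K^b(h\mathcal P^{\mathrm{top}})\simeq\mathrm{Perf}(\mathcal Y)$, natural in the test ring $k$.*

*Proof.* By Proposition 3.2.2, the two functors $\mathbb H$ identify $h\mathcal P^{\mathrm{top}}$ and the coherent category $\mathcal P$ with the same subcategory $\mathcal{BS}$. Both functors are natural in $k$. The coherent category $\mathcal P$ has discrete mapping spectra and generates $\mathrm{Perf}(\mathcal Y)$, so $K^b(\mathcal P)\simeq\mathrm{Perf}(\mathcal Y)$. ∎

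## 5. The spherical equivalence

### 5.1. Descent from the Iwahori level

We treat the two sides together. Let $\mathcal S$ be either the category of $G[\![t]\!]$-equivariant sheaves on $\mathrm{Gr}$ or $\mathrm{QCoh}(\mathcal Y_G)$, and write $\otimes$ for its monoidal product. Let $\pi^*$ be pullback to the Iwahori level, with right adjoint $\pi_*$. Put $\mathcal B=\pi_*\delta$, so that $\pi_*\pi^*F=\mathcal B\otimes F$.

On the topological side, $\mathrm{Gr}$ is homeomorphic to the group of polynomial based loops in a maximal compact subgroup $G_c$. Convolution is induced by multiplication in this group, which is equivariant for conjugation. It is therefore linear over local systems on $BG_c$, and $\mathcal B$ is the local system $k^{G/B}$.

Thus on both sides $\mathcal B$ is a central commutative algebra. Let $\mathcal S^{\mathrm{ev}}$ consist of the objects $F$ with $\pi^*F\in\mathcal P$.

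**Lemma 5.1.1.** *The category $\mathcal S^{\mathrm{ev}}$ is closed under $\otimes$ and contains $\pi_*\mathcal P$.*

*Proof.* The functors $\Theta_s$ and $\omega$ commute with the right action of $\mathcal S$. So if $\pi^*F$ is a retract of a sum of shifts of objects $\Psi\delta$, then $\pi^*(F\otimes F')$ is a retract of the corresponding sum of the objects $\Psi\pi^*F'$. This proves the first claim.

The second claim says that $\pi^*\pi_*$ preserves $\mathcal P$. On the topological side this follows from Lemma 4.1.1 and Proposition 4.1.2. On the coherent side, let $s_1\cdots s_d$ be a reduced word for the longest element $w_0\in W$. We show that $\pi^*\pi_*$ is a retract of $\Theta_{s_1}\cdots\Theta_{s_d}$.

Consider the proper map
$$f:Z'=\mathcal Y\times_{\mathcal Y_{s_1}}\mathcal Y\times\cdots\times_{\mathcal Y_{s_d}}\mathcal Y\longrightarrow Z=\mathcal Y\times_{\mathcal Y_G}\mathcal Y .$$
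The two functors have kernels $\mathcal O_Z$ and $f_*\mathcal O_{Z'}$. By Lemma 2.2.1(c), both $Z$ and $Z'$ have dualizing complex $\mathcal O\langle d\rangle$ relative to the first factor. Hence $f^!\mathcal O_Z\cong\mathcal O_{Z'}$, and we obtain maps
$$\mathcal O_Z\to f_*\mathcal O_{Z'}\to\mathcal O_Z .$$
Their composite is a function $u$ on $Z$.

Modulo $A_+$, the function $u$ restricts to a dilation-invariant function on the Steinberg scheme, which is a cone over $(\check G/\check B)^2$. So it is a constant $c\in\mathbf Z'$.

Over $U$, the components of $Z$ are indexed by $W$, and those of $Z'$ by subwords. Only the full word has product $w_0$. So $f$ is an isomorphism over the component of $w_0$, and $u$ is a unit there. Since $U$ has points in every residue characteristic of $\mathbf Z'$, the constant $c$ is a unit. Hence $u$ is invertible. ∎

Let $\mathcal K^W$ be the category of $W$-equivariant objects of $\mathcal K$. The object $\Theta_WM$ is naturally equivariant; as such we denote it $\mathrm{Coind}\,M$. Put $\mathbb B=\mathrm{Coind}\,R_0$, which is a commutative algebra.

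**Lemma 5.1.2.** *On both sides, $\mathbb H\pi^*$ lifts to a monoidal functor $\mathbb H:h\mathcal S^{\mathrm{ev}}\to\mathcal K^W$, natural in $k$, which takes the central algebra $\mathcal B$ to $\mathbb B$. For $E\in\mathcal P$ we have $\mathbb H\pi_*E\cong\mathrm{Coind}\,\mathbb HE$. For $F\in\mathcal S^{\mathrm{ev}}$, the map*
$$\mathrm{Hom}^\bullet(F,\pi_*E)\to\mathrm{Hom}^\bullet_{\mathcal K^W}(\mathbb HF,\mathrm{Coind}\,\mathbb HE)$$
*is bijective.*

*Proof.* On the coherent side, the $W$-action comes from $\kappa_G$. It preserves the lattices by Proposition 2.3.2. Pullback is symmetric monoidal.

On the topological side, the $W$-action comes from the normalizer of $T$. Global sections define a monoidal functor to local systems on $BG_c$, which is linear over such local systems. For an even sheaf, the restriction of this local system to $BT$ is a sum of even shifts of $k$. So the Künneth formula holds on homotopy groups. It respects the $\Lambda$-gradings because $t^\lambda t^\mu=t^{\lambda+\mu}$.

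The isomorphisms of Lemma 4.1.1 and (4.1) identify $\mathbb H\pi_*E$ with $\mathrm{Coind}\,\mathbb HE$. They are base change maps, so they respect the $W$-actions, the counits, and the algebra structures.

Finally, compose the displayed map with the counit map to $\mathrm{Hom}^\bullet_{\mathcal K}(\mathbb HF,\mathbb HE)$. The composite is bijective by adjunction and Proposition 3.2.2. The counit map is injective, because after inverting $e$ the functor $\mathrm{Coind}$ is ordinary coinduction. So both maps are bijective. ∎

For $a\ge0$, let $\mathcal E_a$ be the idempotent completion of the $\infty$-category of free modules $\mathcal B^{\otimes a+1}\otimes F$ with $F\in\mathcal S^{\mathrm{ev}}$. This is a cosimplicial monoidal additive $\infty$-category. Its mapping spectra are retracts of
$$\mathrm{Map}(F,\mathcal B^{\otimes a+1}\otimes F')=\mathrm{Map}\big(\pi^*F,\pi^*(\mathcal B^{\otimes a}\otimes F')\big),$$
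so they are pure. We write $\mathcal E_a^{\mathrm{top}}$ and $\mathcal E_a^{\mathrm{coh}}$ for the two versions.

**Theorem 5.1.3.** *There is a monoidal equivalence $\lim_a K^b(h\mathcal E^{\mathrm{top}}_a)\simeq\mathrm{Perf}(\mathcal Y_G)$, natural in the test ring $k$.*

*Proof.* By Lemma 5.1.2, on both sides $\mathbb H$ embeds $h\mathcal E_a$ fully faithfully and monoidally in the category of $\mathbb B^{\otimes a+1}$-modules in $\mathcal K^W$. These embeddings are compatible with varying $a$ and $k$.

The free module on $F$ is a retract of the free module on $\mathcal B\otimes F=\pi_*\pi^*F$. So on both sides the essential image consists of the retracts of the modules
$$\mathbb B^{\otimes a+1}\otimes\mathrm{Coind}\,M,\qquad M\in\mathcal{BS}.$$
Hence $h\mathcal E_a^{\mathrm{top}}\simeq\mathcal E_a^{\mathrm{coh}}$ as monoidal categories, naturally in $a$ and $k$.

By purity, $K^b(\mathcal E_a^{\mathrm{coh}})$ is the thick subcategory generated by $\mathcal E_a^{\mathrm{coh}}$ in $\mathrm{Mod}_{\mathcal B^{\otimes a+1}}(\mathrm{QCoh}(\mathcal Y_G))$.

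The algebra $\mathcal B$ is perfect. It has full support because $\pi$ is surjective. So $\mathcal B\otimes-$ preserves limits and, as one sees on affine charts, is conservative. The Barr–Beck theorem [HA, Theorem 4.7.3.5] gives
$$\mathrm{QCoh}(\mathcal Y_G)\simeq\lim_a\mathrm{Mod}_{\mathcal B^{\otimes a+1}}(\mathrm{QCoh}(\mathcal Y_G)).$$

An object whose images lie in the subcategories $K^b(\mathcal E_a^{\mathrm{coh}})$ is dualizable at each level, so it is perfect. Conversely, let $V$ be perfect. By Proposition 4.2.3, $\mathcal B\otimes V=\pi_*\pi^*V$ lies in the thick subcategory generated by $\pi_*\mathcal P$. The free module on $V$ is a retract of the free module on $\mathcal B\otimes V$, so it lies in $K^b(\mathcal E_a^{\mathrm{coh}})$. ∎

### 5.2. Descent to the sphere

From now on $k$ is admissible.

**Construction 5.2.1.** The rings
$$k_{n,m}=\tau_{\le2m}(k\otimes\mathrm{MU}^{\otimes n+1})$$
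are test rings. They form a diagram which is cosimplicial in $n$ and is a tower in $m$. Put $\mathcal Y_{P,k}=\mathrm{colim}_{n,m}\,\mathcal Y_P(k_{n,m})$, so that
$$\mathrm{Perf}(\mathcal Y_{P,k})=\lim_{n,m}\mathrm{Perf}(\mathcal Y_P(k_{n,m})).$$

For an idempotent complete additive $\infty$-category $\mathcal E$, let $\mathrm{St}(\mathcal E)$ be its stable envelope. This is the thick subcategory generated by the representable objects in additive presheaves of spectra, as in [Ps]. If $\mathcal E$ is a full subcategory of a stable category, then mapping spectra between representables are the connective covers of the original ones. For an ordinary additive category, $\mathrm{St}=K^b$. Put
$$\mathrm{Sph}^{\mathrm{fil}}(k)=\lim_{a,n,m}\mathrm{St}\big(\mathcal E_a^{\mathrm{top}}(k_{n,m})\big),\qquad \mathrm{Sph}^{\mathrm{gr}}(k)=\lim_{a,n,m}K^b\big(h\mathcal E_a^{\mathrm{top}}(k_{n,m})\big).$$

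Evenness is tested over the test ring $\mathbf Z'$. So it is preserved by base change and, by Lemma 5.1.1, by convolution. Taking free modules therefore defines a monoidal functor $\nu$ from even sheaves to $\mathrm{Sph}^{\mathrm{fil}}(k)$. Let $F^{\mathrm{gr}}$ be the image of $\nu F$ in $\mathrm{Sph}^{\mathrm{gr}}(k)$.

In the Iwahori case, omit $a$ and use $\mathcal P^{\mathrm{top}}$ in place of $\mathcal E_a^{\mathrm{top}}$.

*Proof of Theorem 1.2.2.* Part (b) follows from Theorem 5.1.3 by taking the limit over $n$ and $m$. The equivalence in (c) follows in the same way from Theorem 4.2.4.

For (a), put $F'_{a,n,m}=\mathcal B^{\otimes a+1}\otimes F'\otimes_kk_{n,m}$, and define
$$\mathrm{Fil}^j=\Sigma^{2j}\mathrm{Map}(\nu F\langle j\rangle,\nu F')=\lim_{a,n,m}\tau_{\ge2j}\mathrm{Map}(F,F'_{a,n,m}).$$
This filtration is complete, because limits commute with one another. Each $\mathrm{Map}(F,F'_{a,n,m})$ is even, so the graded pieces are as stated. The cofiber of $\mathrm{Fil}^j\to\lim\mathrm{Map}(F,F'_{a,n,m})$ is concentrated in degrees less than $2j$. Hence the colimit of the filtration is $\lim\mathrm{Map}(F,F'_{a,n,m})$.

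It remains to identify this limit with $\mathrm{Map}(F,F')$. For constructible sheaves, $!$-restriction to an orbit is computed by a finite limit, so it commutes with the tensor products above. Filtering by orbits, we may therefore replace $F'$ by an equivariant local system on one orbit, and work fiberwise.

On a fiber, the cosimplicial direction $a$ is split by a point of $G/B$. The fiber of $F'$ is a perfect $k$-module, so we are reduced to the equivalence $k\simeq\lim_{n,m}k_{n,m}$. This holds because connective spectra are Postnikov complete and $\mathrm{MU}$-nilpotent complete.

The filtration in the Iwahori case is treated identically. ∎

Corollary 1.2.3 is the spectral sequence of this filtration. For its last assertion, take $F=F'$ to be the unit.

Part (a) says that $\mathrm{Sph}^{\mathrm{fil}}(k)$ is a one-parameter family, with parameter the natural map $\tau:\Sigma^2\nu F\to\nu F\langle1\rangle$. On the thick subcategory generated by the $\nu F$, inverting $\tau$ gives $\mathrm{Sph}(k)$, and killing $\tau$ gives a full subcategory of $\mathrm{Sph}^{\mathrm{gr}}(k)$. The next lemma describes $\mathrm{Sph}(k)$ in terms of orbits.

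**Lemma 5.2.2.** *The category $\mathrm{Sph}(k)$ is generated by the extensions by zero of equivariant local systems with even fiber on the orbits $\mathrm{Gr}^\lambda$.*

*Proof.* An even sheaf is built from such extensions. For the converse, by induction on $\lambda$ it suffices to extend such a local system $\mathcal L$ to an even sheaf on the closure of $\mathrm{Gr}^\lambda$.

Write $\mathrm{Gr}^\lambda=G[\![t]\!]\times^PO$, where $P\supset I$ is a parahoric subgroup and $O$ is a $P$-orbit which is an affine space. Then $\mathcal L$ comes from a local system on $BP$.

The closure of $O$ has a $P$-equivariant generalized Bott–Samelson resolution which is an isomorphism over $O$ [JMW, §4.1]. The direct image $Q$ of the constant sheaf is obtained from a skyscraper sheaf by pullbacks and pushforwards between parahoric levels. It is therefore even, by Lemma 4.1.1 over $\mathbf Z'$. The pushforward of $\mathcal L\otimes Q$ along $P\backslash\mathrm{Gr}\to G[\![t]\!]\backslash\mathrm{Gr}$ is the required extension. ∎

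**Remark 5.2.3.** Suppose that $\pi_*k$ is itself even and finite free over $\mathbf Z'$ in each degree, as for $\mathrm{MU}$ and $\mathrm{ku}$. Then the same proof works with the tower $\tau_{\le2m}k$ in place of $k_{n,m}$, and the dual stack lives over $\mathrm{Spec}(\pi_{2*}k)/\mathbf G_m$. This is the version used in Example 1.2.4.

## Appendix A. Questions/further directions

1. **The prime $2$.** Equation (2.4) is solvable exactly when the cocycle
$$w\mapsto\sum_{\alpha>0,\ w^{-1}\alpha<0}\alpha\otimes d_\alpha$$
has trivial class in $H^1(W,X^*(T)\otimes D)$. This class is killed by $2$, but it can be nonzero. For $G=\mathrm{PGL}_2$ and $k=\tau_{\le2}\mathrm{ku}$, we have $D=\mathbf Q/\mathbf Z$ and $d_\alpha=\frac12$. The reflection acts by $-1$ on both $X^*(T)$ and $D$, so (2.4) has no solution. Is the special fiber at $2$ a twist of $\mathrm{Perf}(\mathcal Y_G)$ by this class? Does the class vanish for simply-connected $G$?

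2. **Genuine equivariance.** The expectation in [D2, §5.3] is stated for genuine equivariant $\mathrm{MU}$. It asks that $\mathrm{Spec}\,\mathrm{MU}^T_*(\Omega G)$ be pulled back from a coarse quotient by $W$. For nontrivial $W$, this cannot hold $W$-equivariantly.

   Indeed, by tom Dieck [tD], inverting all Euler classes in $\pi^T_*\mathrm{MU}$ gives $\mathrm{MU}_*[e_\chi^{\pm1},b_{i,\chi}]$, with $W$ permuting the nontrivial characters $\chi$. This ring has a $W$-fixed point, given by $e_\chi=1$ and $b_{i,\chi}=0$. By localization, the fiber of the group scheme there is $\check T$ with its usual, nontrivial, $W$-action. What is the correct genuine statement?

3. **More structure.** Can Theorem 1.2.2 be made $\mathbf E_3$-monoidal? Do the module categories of affine spherical varieties degenerate to Lagrangian morphisms to $\mathcal Y_{G,k}$, as [D2] predicts for $\mathrm{ku}$?
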